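# The Khintchine and Groshev theorems for self-similar measures on nondegenerate manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\lambda$ be a probability measure on the similarities $\phi(s)=r_\phi O_\phi s+b_\phi$ of $\mathbb R^d$. Assume that:

- no proper affine subspace is invariant under $\lambda$-almost every $\phi$;
- $\int(r_\phi^{\epsilon}+r_\phi^{-\epsilon}+|b_\phi|^\epsilon)\,d\lambda<\infty$ for some $\epsilon>0$;
- $\ell=-\int\log r_\phi\,d\lambda>0$.

Let $\sigma$ be the $\lambda$-stationary probability measure. For non-increasing $\psi:\mathbb N\to[0,\infty)$, put
$$W(\psi)=\{x\in\mathbb R^n:\|qx+p\|_\infty<\psi(q)\text{ for infinitely many }(p,q)\in\mathbb Z^n\times\mathbb N\},$$
$$W^*(\psi)=\{x\in\mathbb R^n:|a_0+a\cdot x|<\psi(\|a\|_\infty)\text{ for infinitely many }(a_0,a)\in\mathbb Z\times(\mathbb Z^n\setminus0)\}.$$
A submanifold of $\mathbb R^n$ is *nondegenerate* at a point if the partial derivatives of positive order of a local parametrization span $\mathbb R^n$ there.

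**Previous results.** Bénard, He and Zhang [BHZ1, BHZ2] proved Khintchine's dichotomy for $\sigma$. Shao [S] extended it to $h_*\sigma$, where $h:\mathbb R^d\to\mathbb R^d$ is a uniformly $C^{1+\alpha}$ local diffeomorphism. Weighted versions for product measures appear in [AG, Z]. These results all concern codimension zero.

For Lebesgue measure on nondegenerate manifolds, the dichotomy is proved in [B2, BY, BD] for $W$ and in [B1, BKM, BBKM] for $W^*$. For absolutely friendly measures pushed to such manifolds, Kleinbock, Lindenstrauss and Weiss [KLW] proved extremality, which is the case $\psi(q)=q^{-1/n-\epsilon}$.

Shao [S, Problem 5.2] asked whether the full dichotomy holds for self-similar measures on nondegenerate manifolds. We prove that it does, in every dimension and codimension, for both kinds of approximation.

**Theorem A.** *Let $1\le d\le n$ and let $\mathcal M\subset\mathbb R^n$ be a $d$-dimensional $C^\infty$ submanifold. Let $h$ be a $C^1$ map from an open set of full $\sigma$-measure into $\mathcal M$. Suppose that for $\sigma$-almost every $s_0$, the map $Dh(s_0)$ is injective, $\mathcal M$ is nondegenerate at $h(s_0)$, and for some $C,\alpha>0$,*
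$$|h(s)-h(s')-Dh(s')(s-s')|\le C|s-s'|^{1+\alpha}\quad\text{for }s,s'\in\operatorname{supp}\sigma\text{ near }s_0.\tag{1}$$
*Then for every non-increasing $\psi$,*
$$h_*\sigma(W(\psi))=\begin{cases}0,&\sum\psi(q)^n<\infty,\\1,&\sum\psi(q)^n=\infty,\end{cases}\qquad h_*\sigma(W^*(\psi))=\begin{cases}0,&\sum q^{n-1}\psi(q)<\infty,\\1,&\sum q^{n-1}\psi(q)=\infty.\end{cases}$$

The first statement with $\mathcal M=\mathbb R^d$ contains the main theorem of [S]. A new case is $h(s)=(s,s^2,\dots,s^n)$ with $n\ge2$ and $\sigma$ the middle-thirds Cantor measure.

The dynamical input is as follows. Let $X$ be the space of unimodular lattices in $\mathbb R^{n+1}=\mathbb R^d\oplus\mathbb R\oplus\mathbb R^{n-d}$, with its usual Riemannian metric. Write $\operatorname{sys}$ for the length of a shortest nonzero vector. For $s\in\mathbb R^d$, $t\in\mathbb R$ and $A\in GL_d(\mathbb R)$, set
$$u(s)(\mathbf y,q,\mathbf w)=(\mathbf y+qs,q,\mathbf w),\qquad a_t=\operatorname{diag}(e^{\frac t{d+1}}I_d,e^{-\frac{dt}{d+1}},I),\qquad \tilde A=|\det A|^{-\frac1{n+1}}\operatorname{diag}(A,1,I).$$

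**Theorem B.** *There are $\epsilon,M_0>0$, depending only on $\lambda$ and $n$, such that for all $M\ge M_0$, $y\in X$, $|v|\le1$ and all $1$-Lipschitz $F:X\to[0,1]$,*
$$\Big|\int\big(F(u(v)a_Mu(s)y)-F(a_Mu(s)y)\big)\,d\sigma(s)\Big|\le e^{-\epsilon M}+\sigma\Big\{s:\min_{0\le t\le M}\operatorname{sys}(a_tu(s)y)<e^{-\epsilon M}\Big\}.$$

This gives almost invariance under $u(\mathbb R^d)$. For $n>d$ equidistribution can fail, since $y$ may lie on a closed $SL_{d+1}(\mathbb R)$-orbit. Our proof does not give an explicit $\epsilon$.

**Method and credit.** If Theorem B fails, we condition a random walk on a bad event of subexponential probability. Submodularity shows that the entropies of the conditioned walk increase with time. We deduce that the walk has almost full dimension along $SL_{d+1}$ just before the final time, and this contradicts a Plancherel estimate.

The random walk comes from [SW]. The principle that random slicing preserves dimension is central to [BH, BHZ2], and our entropy comparison is in the spirit of [LY]. The convolution arguments adapt [KV, H]. The nondivergence argument adapts [KM, EMM], the lattices attached to $\mathcal M$ follow [BKM, BY], and the linearization of $h$ follows [S].

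## 2. Preliminaries

We use two facts from [BHZ2, Lemma 3.1 and Theorem 4.4]. First, $\int|s|^\gamma d\sigma<\infty$ for small $\gamma>0$. Second, for each $D$ there is $\gamma_D>0$ such that
$$\sigma\{|P|\le\rho\|P\|\}\ll_D\rho^{\gamma_D}\qquad(\rho>0)\tag{2}$$
for all nonzero polynomials $P$ of degree at most $D$. Here $\|P\|$ is the coefficient norm. Fix a small $\gamma\le\min(1,\gamma_1)$ for which also $\int r_\phi^\gamma d\lambda<1$ and $\int|b_\phi|^\gamma d\lambda<\infty$. After a translation, $0\in\operatorname{supp}\sigma$.

Let $\omega=(\phi_1,\phi_2,\dots)$ have law $\mathbf P=\lambda^{\otimes\mathbb N}$. We call the $\phi_j$ *letters*. Write $\phi_1\cdots\phi_j=r_jO_j(\cdot)+b_j$. Almost surely $b_j\in\operatorname{supp}\sigma$, and $s=\lim b_j$ has law $\sigma$. Let $s_j$ be the corresponding limit for $\omega_j=(\phi_{j+1},\dots)$, so that $s=r_jO_js_j+b_j$.

By the Chernoff and Markov inequalities, for each $\delta>0$ there is $c>0$ such that with probability $1-O(e^{-cT})$,
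$$|\log r_j+j\ell|\le\delta T\quad\text{and}\quad|s_j|\le e^{\delta T}\qquad(0\le j\le T/\ell).\tag{3}$$

We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy. Recall that
$$\mathbb E_{\mathbf Q}Z\le D(\mathbf Q\|\mathbf P)+\log\mathbb E_{\mathbf P}e^Z.\tag{4}$$
Thus if $D(\mathbf Q\|\mathbf P)=o(T)$, events of $\mathbf P$-probability $O(e^{-cT})$ have $\mathbf Q$-probability $o(1)$. Let $\mathcal D_t$ be the partition of $\mathbb R^d$ into dyadic cubes of side $2^{-t}$.

**Lemma 1.** *For each $\epsilon>0$ there is $k$ with the following property. Let $\mathbf Q=\mathbf Q_T$ satisfy $D(\mathbf Q\|\mathbf P)=o(T)$, and let $S$ be the sum of $k$ independent samples of $s$ under $\mathbf Q$. Then $H(\mathcal D_T(S)\mid\mathcal D_0(S))\ge(d-\epsilon)T\log2$ for large $T$.*

*Proof.* Put $J=\lfloor T/\ell\rfloor$. For large $R$, let $\Phi(s)=R+|s|^\gamma$ and $\Phi'(s)=\int\Phi(\phi s)\,d\lambda(\phi)$. Integrating out $\phi_1,\phi_2,\dots$ in turn gives
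$$\mathbb E_{\mathbf P}\Big[\Phi(s)\prod_{j=1}^J(\Phi/\Phi')(s_j)\Big]=\int\Phi\,d\sigma.$$
The function $\log(\Phi/\Phi')$ is at least $-O(1/R)$ everywhere. Where $|s|^\gamma\ge R$, it exceeds a positive constant independent of $R$. So (4) gives
$$J^{-1}\sum_{j\le J}\mathbf Q(|s_j|^\gamma\ge R)\le O(1/R)+o(1).$$

Choose $j\le J$ uniformly and fix $m$. By the chain rule and Pinsker's inequality, the law of $(\phi_{j+1},\dots,\phi_{j+m})$ given the first $j$ letters tends to $\lambda^{\otimes m}$ in total variation, in probability. We have $s_j=\phi_{j+1}\cdots\phi_{j+m}(s_{j+m})$, and $s_{j+m}$ is tight by the last display. Hence the conditional law $\sigma_j$ of $s_j$ tends weakly to $\sigma$, in probability.

Consequently there are $c_0>0$ and a ball, both depending only on $\sigma$, with this property. For all but an expected $o(T)$ indices $j\le J$, the measure $\sigma_j$ gives the ball mass at least $c_0$, and its normalized restriction has covariance at least $c_0I$.

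For an integer $t\in[1,T]$, let $j(t)$ be the first $j$ with $r_j\le2^{-t}$. With probability $1-o(1)$, $j(T)\le J$. Each $j$ equals $j(t)$ for at most $1+|\log_2r_{\phi_j}|$ values of $t$. By (4) and the exponential moment, for large $R_1=R_1(\epsilon,\lambda)$ the expected number of $t$ with $|\log r_{\phi_{j(t)}}|>R_1$ is at most $\epsilon T+o(T)$.

Therefore, for all but $3\epsilon T$ values of $t$, the law of $2^ts$ is a mixture in which weight at least $c_0/2$ is carried by measures of bounded diameter and covariance at least $c_0e^{-2R_1}I$. The law of $2^tS$ is then, up to a weight tending to $0$ as $k\to\infty$, a mixture of translates of convolutions of $\lfloor c_0k/4\rfloor$ such measures.

Choose $K$ large, then $k$ large, and then $p\in\mathbb N$ with $2^{-p}\sqrt k\in[K,2K]$. By the central limit theorem, these convolutions rescaled by $2^{-p}$ are uniformly weakly close to Gaussians of covariance $\asymp_\epsilon K^2$. All their translates therefore have $H(\mathcal D_1\mid\mathcal D_0)\ge(d-\epsilon)\log2$. Concavity of conditional entropy gives
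$$H(\mathcal D_{t-p+1}(S)\mid\mathcal D_{t-p}(S))\ge(d-2\epsilon)\log2.$$
Sum over $t$ and rename $\epsilon$. ∎

## 3. Proof of Theorem B

### 3.1. A conditioned walk

Suppose the theorem fails. Then it fails along sequences $M\to\infty$ and $\epsilon\to0$, with $y,v,F$ depending on $M$. Put $f=F\circ u(v)-F$, $\zeta=e^{-\epsilon M}/2$, and
$$x_j=\tilde O_j^{-1}a_{-\log r_j}u(b_j)y,\qquad G_{O,\tau}(x)=\int f(\tilde Oa_\tau u(s)x)\,d\sigma(s).$$
Then
$$u(s_j)x_j=\tilde O_j^{-1}a_{-\log r_j}u(s)y.\tag{5}$$
So $Z_j=G_{O_j,M+\log r_j}(x_j)$ is the conditional expectation of $f(a_Mu(s)y)$ given the first $j$ letters. Stopping this martingale when $|Z_j|\le\zeta$ gives
$$|Z_0|\le\zeta+\mathbf P(|Z_j|>\zeta\text{ for all }j\le M/\ell).$$

Combine this with the assumed failure, with (5), and with (3) for $\delta\to0$ slowly. We obtain an event of probability $e^{-o(M)}$ on which, uniformly for $j\le M/\ell$,
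$$|Z_j|>\zeta,\qquad\log r_j=-j\ell+o(M),\qquad|s_j|\le e^{o(M)},\qquad\operatorname{sys}(x_j)\ge e^{-o(M)}.\tag{6}$$
Let $\mathbf Q$ be $\mathbf P$ conditioned on this event. Then $D(\mathbf Q\|\mathbf P)=o(M)$.

**Conventions.** We now work under $\mathbf Q$.

- $A\lesssim B$ means $A\le e^{o(M)}B$ uniformly, and $A\approx B$ means $A\lesssim B\lesssim A$.
- $\mathsf H$ and $\mathsf I$ are the limits of $H/M$ and $I/M$ along a fixed nonprincipal ultrafilter. Other parameters are fixed before this limit is taken.
- A variable *determines* another if the corresponding conditional $\mathsf H$ is zero.
- A real subscript $t\in[0,1)$ on $x,s,\omega$ stands for $\lfloor tM/\ell\rfloor$, and $\mathcal F_t$ denotes the letters up to that index.

Our discrete variables take $e^{O(M)}$ values given the conditioning, so events of probability $o(1)$ do not affect $\mathsf H$.

Since $\mathbf P$ is a product measure, $\mathsf I(\mathcal F_t;\omega_t)=0$. We will also use copies $\omega^1,\dots,\omega^J$ of $\omega_t$ that are conditionally independent given $\mathcal F_t$, with limit points $s^1,\dots,s^J$. The joint law of $\mathcal F_t$ and these copies has relative entropy $o(M)$ with respect to the law of independent $\lambda$-letters. So each copy has zero $\mathsf I$ with $\mathcal F_t$ and all other copies taken together.

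### 3.2. Cells

Let $\mathfrak g=\mathfrak{sl}_{n+1}(\mathbb R)$, with Euclidean norm $|\cdot|$. A norm $N$ on $\mathfrak g$, depending on $M$, is *admissible* if
$$|\cdot|\lesssim N\le e^{O(M)}|\cdot|,\qquad N([Y,Y'])\lesssim N(Y)N(Y').$$
The maximum $N\vee N'$ of two admissible norms is admissible. Write $B_N$ for the unit ball.

For a small constant $c>0$ we have
$$|Y|,|Y'|\le c\ \text{ and }\ N(Y),N(Y')\lesssim1\quad\Longrightarrow\quad N(\log(e^Ye^{Y'}))\lesssim1.\tag{7}$$
Indeed, $\log(e^Ye^{Y'})=Y+\int_0^1\Psi(e^{\operatorname{ad}Y}e^{\tau\operatorname{ad}Y'})Y'd\tau$, where $\Psi(z)=z\log z/(z-1)$. By Cayley–Hamilton, each power series here is a polynomial of bounded degree with bounded coefficients. The $N$-operator norms of $\operatorname{ad}Y$ and $\operatorname{ad}Y'$ are $\lesssim1$, which proves (7).

All random points below have $\operatorname{sys}\gtrsim1$, and hence injectivity radius $\gtrsim1$. Choose $\rho=e^{-o(M)}$ so small that $B=\rho B_N$ is much smaller than this radius and than $c$. Take a maximal family $(p_i)$ in $X$ with the sets $\exp(B)p_i$ disjoint. The sets $\exp(B)^2p_i$ cover $X$. Partition $X$ into subsets of these sets, and let $[x]_N$ be the cell containing $x$.

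Norms and group elements may depend on the conditioning. Rounding norms to a countable family makes the choices measurable.

**Lemma 2.** *For admissible $N,N'$:*

1. *If $N\lesssim N'$, then $[x]_{N'}$ determines $[x]_N$, and $\mathsf H([x]_{N'}\mid[x]_N)\le\lim M^{-1}\log(\operatorname{vol}B_N/\operatorname{vol}B_{N'})$. Also $\mathsf H([x]_{|\cdot|})=0$.*
2. *$[x]_N$ determines $[e^Yx]_N$ for any random $Y$ with $|Y|\le c/2$ and $N(Y)\lesssim1$.*
3. *$[x]_N$ and $[x]_{N'}$ together determine $[x]_{N\vee N'}$.*
4. *If $N\circ\operatorname{Ad}g$ is admissible, then $[gx]_N$ and $[x]_{N\circ\operatorname{Ad}g}$ determine each other, given $g$.*

*Proof.* Suppose $N\lesssim N'$. A set $\{e^Yp:|Y|\le 3c/4,\ N(Y)\lesssim1\}$ meets $\lesssim\operatorname{vol}B_N/\operatorname{vol}B_{N'}$ cells of $N'$. To see this, lift the disjoint neighbourhoods of their centres to the group, apply (7), and compare Haar volumes. In particular, the choices of $\rho$ and of the partition do not matter.

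This count and the finite volume of $X$ give (1) and (2). For (3), the small displacement between two points sharing both cells is unique, so it is $\lesssim1$ in both norms. For (4), use $ge^Yx=e^{\operatorname{Ad}(g)Y}gx$, decreasing $\rho$ if necessary. ∎

### 3.3. Random slices

Let $V=\mathbb R^d\oplus\mathbb R$ and $V'=\mathbb R^{n-d}$. Decompose $\mathfrak g=\bigoplus_{i=0}^3\mathfrak g_i$, where
$$\mathfrak g_1=\operatorname{Hom}(V',V),\qquad\mathfrak g_2=\operatorname{Hom}(V,V'),\qquad\mathfrak g_3=\mathfrak{sl}(V),$$
and $\mathfrak g_0$ is the centralizer of $\mathfrak g_3$. For $\mathbf k\in\mathbb R^3$ put
$$N_{\mathbf k}(Y)=\max\big(|Y_0|,\ \max_{i\ge1}e^{k_iM}|Y_i|\big),\qquad N^\eta_{\mathbf k}=e^{\eta M}N_{\mathbf k}.$$
Block multiplication shows that $N_{\mathbf k}$ is admissible on the cone
$$\mathcal K=\{\mathbf k\in[0,\infty)^3:k_3\le k_1+k_2\}.$$
For $\mathbf k\in\mathcal K$ and $\eta>0$, every norm within a factor $e^{\eta M/3}$ of $N^\eta_{\mathbf k}$ is then admissible.

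Let $v_s=(-s,1)\in V$. Define subspaces $\mathfrak s_i(s)\subset\mathfrak c_i(s)\subset\mathfrak g_i$ and constants by this table.

| $i$ | $\mathfrak s_i(s)$ | $\mathfrak c_i(s)$ | $w_i$ | $w_i'$ | $\theta_i$ | $\theta_i'$ |
|---|---|---|---|---|---|---|
| 1 | $\operatorname{im}Y\subset\mathbb Rv_s$ | $\mathfrak s_1(s)$ | $\frac1{d+1}$ | $\frac d{d+1}$ | $\frac d{d+1}$ | $\frac1{d+1}$ |
| 2 | $Yv_s=0$ | $\mathfrak s_2(s)$ | $\frac d{d+1}$ | $\frac1{d+1}$ | $\frac1{d+1}$ | $\frac d{d+1}$ |
| 3 | $\operatorname{im}Y\subset\mathbb Rv_s$, $Yv_s=0$ | $Yv_s\in\mathbb Rv_s$ | $1$ | $1$ | $\frac1{d+2}$ | $\frac1{d+2}$ |

Note that $\theta_iw_i=\theta_i'w_i'$ and $\theta_1\ge\theta_2>\theta_3$. For $|s|\lesssim1$, $m\geq 0$ and $Y\in\mathfrak g_i$, the weights of $a_t$ give
$$|\operatorname{Ad}(a_{mM}u(s))Y|\approx\max\big(e^{w_imM}\operatorname{dist}(Y,\mathfrak c_i(s)),\ \operatorname{dist}(Y,\mathfrak s_i(s)),\ e^{-w_i'mM}|Y|\big).\tag{8}$$

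Fix $t_0\le t$, and abbreviate $\mathsf H([x_t]_N\mid[x_t]_{N'},\omega_{t_0})$ to $\mathsf H(N\mid N')$.

**Lemma 3.** *Let $\mathbf k$ and $\mathbf k'=\mathbf k+m\mathbf e_i$, with $m\geq0$, lie within $\eta/10$ of a common point of $\mathcal K$. Put $N=N^\eta_{\mathbf k}$ and $N'=N^\eta_{\mathbf k'}$. Let $(\mathfrak a,\vartheta)$ be $(\mathfrak c_i,1-\theta_i)$ or $(\mathfrak s_i,\theta_i')$. If an admissible norm $N^*$, depending on $\omega_t$, satisfies $N^*(Y)\gtrsim e^{(\eta+k_i')M}\operatorname{dist}(Y_i,\mathfrak a(s_t))$, then*
$$\mathsf H(N'\mid N,N^*)\le\vartheta\,\mathsf H(N'\mid N).$$

*Proof.* Take $d+2$ copies of $\omega_t$. Condition on all of them and on the letters between $t_0$ and $t$. For a subspace $\mathfrak b\subset\mathfrak g_i$ set
$$N_{\mathfrak b}(Y)=N(Y)\vee e^{(\eta+k_i')M}\operatorname{dist}(Y_i,\mathfrak b),\qquad e(\mathfrak b)=\mathsf H(N'\mid N_{\mathfrak b}).$$
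The extra copies carry zero information. Hence $e(0)=0$ and $e(\mathfrak g_i)=\mathsf H(N'\mid N)$. For the same reason, the numbers $e(\mathfrak a(s^j))$ have a common value $e_*\ge\mathsf H(N'\mid N,N^*)$.

By (2) and (4), with probability $1-o(1)$ every determinant formed from $d+1$ of the vectors $v_{s^j}$ is $\approx1$ in absolute value. A matrix $g$ with $\|g^{\pm1}\|\lesssim1$ then carries their lines to a fixed projective frame. Thus $N_{\mathfrak b}\vee N_{\mathfrak b'}\approx N_{\mathfrak b\cap\mathfrak b'}$ for the finitely many sums and intersections of the $\mathfrak a(s^j)$ used below. Submodularity of entropy gives
$$e(\mathfrak b)+e(\mathfrak b')\le e(\mathfrak b+\mathfrak b')+e(\mathfrak b\cap\mathfrak b').$$
If $J$ of the spaces $\mathfrak a(s^j)$ are in direct sum, iteration gives $e_*\le e(\mathfrak g_i)/J$. If $J$ of them have zero intersection, it gives $e_*\le(1-1/J)e(\mathfrak g_i)$.

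The first case applies to $\mathfrak s_1$ with $J=d+1$. The second applies to $\mathfrak s_2$ with $J=d+1$. It also applies to $\mathfrak c_3$ with $J=d+2$, since only scalars preserve all lines of a projective frame. Finally, $\mathfrak s_3$ has dimension $d$ and is the annihilator of $\mathfrak c_3$ under the trace form. So the first case applies to it with $J=d+2$. ∎

### 3.4. Entropy increases with time

For $\mathbf k\in\mathcal K$, let $\mathsf F_t(\mathbf k)=\mathsf H([x_t]_{N_{\mathbf k}})$. By Lemma 2, such entropies are Lipschitz in $\mathbf k$, vanish at $0$, and change by $O(\eta)$ when $N_{\mathbf k}$ is replaced by $N^\eta_{\mathbf k}$. The constants depend only on $n$.

**Lemma 4.** *For $t_0\le t<1$ and $\mathbf k\in\mathcal K$,*
$$0\le\mathsf I(\omega_{t_0};[x_t]_{N_{\mathbf k}})\le\mathsf F_t(\mathbf k)-\mathsf F_{t_0}(\mathbf k).$$

*Proof.* Fix $\eta>0$ and let $m\le\eta/20$. A bar denotes convolution in $\mathbf k$ with a smooth probability density supported in the ball of radius $\eta/20$. Put
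$$N=N^\eta_{\mathbf k},\qquad N^*=N\circ\operatorname{Ad}(a_{mM}u(s_t)),\qquad\bar{\mathsf F}_t=\overline{\mathsf H(N)},\qquad\mathcal L=\sum_i\theta_iw_i\partial_{k_i}.$$
By (5) and (6), $x_{t+m}=g\,a_{mM}u(s_t)x_t$, where $g$ depends only on $\omega_t$, acts only on $V$, and has $\|g^{\pm1}\|\lesssim1$. So $[x_{t+m}]_N$ and $[x_t]_{N^*}$ determine each other, given $\omega_{t_0}$.

We claim that
$$\overline{\mathsf H(N^*\mid N)}\ge m\mathcal L\bar{\mathsf F}_t-O_\eta(m^2),\qquad\overline{\mathsf H(N\mid N^*)}\le m\mathcal L\bar{\mathsf F}_t+O_\eta(m^2).\tag{9}$$
Write $\mathbf w=(w_i)$ and $\mathbf w'=(w_i')$. By (8), $N^\eta_{\mathbf k-m\mathbf w'}\lesssim N^*\lesssim N^\eta_{\mathbf k+m\mathbf w}$.

Move from $\mathbf k$ to $\mathbf k+m\mathbf w$ one coordinate at a time, and let $\Delta_i$ be the three entropy increments. The chain rule and Lemma 3 for $\mathfrak c_i$ give
$$\mathsf H(N^*\mid N)=\sum\Delta_i-\mathsf H(N^\eta_{\mathbf k+m\mathbf w}\mid N,N^*)\ge\sum\theta_i\Delta_i.$$
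Likewise, let $\Delta_i'$ be the increments from $\mathbf k-m\mathbf w'$ to $\mathbf k$. Lemma 3 for $\mathfrak s_i$ gives $\mathsf H(N\mid N^*)\le\sum\theta_i'\Delta_i'$. Now (9) follows from Taylor's formula and $\theta_iw_i=\theta_i'w_i'$.

Since $\mathsf H(N^*)-\mathsf H(N)=\mathsf H(N^*\mid N)-\mathsf H(N\mid N^*)$, we get $\bar{\mathsf F}_{t+m}\ge\bar{\mathsf F}_t-O_\eta(m^2)$. Sum from $t_0$ to $t$, let $m\to0$, and then let $\eta\to0$. This gives $\mathsf H([x_t]_{N_{\mathbf k}}\mid\omega_{t_0})\ge\mathsf F_{t_0}(\mathbf k)$, as required. ∎

### 3.5. The entropy of an orbit segment

Let $\mathbf w^i$ be $\mathbf w$ with all coordinates after the $i$-th replaced by zero. These vectors lie in $\mathcal K$. Set $\theta_4=0$ and define
$$E_i(t,L)=\mathsf F_t(L\mathbf w^i),\qquad\Theta_t(L)=\sum_{i=1}^3\theta_i(E_i-E_{i-1})=\sum_{i=1}^3(\theta_i-\theta_{i+1})E_i,$$
$$\mathsf D_t(L)=d(d+2)L-(E_3-E_2).$$
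Thus $\mathsf D\ge0$ measures the failure of full dimension along $\mathfrak g_3$. By Lemma 4, $E_i$ and $\Theta$ are non-decreasing in $t$.

Let $\mathfrak u$ be the Lie algebra of $u(\mathbb R^d)$, and put
$$N^B(Y)=|Y|\vee|\operatorname{Ad}(a_{LM}u(s_t))Y|,\qquad N^U(Y)=|Y|\vee\min_{Z\in\mathfrak u}N_{L\mathbf w}(Y-Z).$$
Both norms are admissible. For $N^U$, this uses that $\mathfrak u$ is abelian and that $\operatorname{ad}\mathfrak u$ preserves each $\mathfrak g_i$. Define
$$\mathsf B_t(L)=\mathsf H([x_t]_{N^B}\mid\omega_t),\qquad\mathsf U_t(L)=\mathsf H([x_t]_{N_{L\mathbf w}}\mid[x_t]_{N^U}).$$

**Lemma 5.** *For $t+L<1$ and $l>0$,*
$$\Theta_t(L)+\max\big(0,\ \theta_3\mathsf D_t(L)+\mathsf U_t(L)-dL\big)\le\mathsf B_t(L)\le\frac Ll\,\Theta_{t+L}(l)+O(l).$$

*Proof of the lower bound.* Take $t_0=t$. By (8), $N^B\lesssim N_{L\mathbf w}$, so
$$E_3-\mathsf B=\sum_{i=1}^3\mathsf H(N_{L\mathbf w^i}\mid N_{L\mathbf w^{i-1}},N^B).$$
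Multiply all norms by $e^{\eta M}$, divide the $i$-th segment into short steps, apply Lemma 3 to each step, and let $\eta\to0$. This bounds the $i$-th term by $(1-\theta_i)(E_i-E_{i-1})$. Hence $\mathsf B\ge\Theta$.

The third term also equals $E_3-E_2-\mathsf H(N^B\mid N_{L\mathbf w^2})$. We have $N_{L\mathbf w^2}\lesssim N^U$. Also $N^U\vee N^B\approx N_{L\mathbf w}$, because $N^B=e^{LM}|\cdot|$ on $\mathfrak u$. So the third term is at most $E_3-E_2-\mathsf U$. This gives $\mathsf B\ge\Theta+\theta_3\mathsf D+\mathsf U-dL$.

*Proof of the upper bound.* Let $m=L/J\le\eta/20$ and $C_j=[x_{t+jm}]_{N^\eta_{\mathbf k}}$. Given $\omega_t$, the cells $C_0,\dots,C_J$ determine $[x_t]_{N^B}$. This follows by backward induction from Lemma 2(3) and (4). At each stage the accumulated norm dominates $N^\eta_{\mathbf k}$, so its pullback by one step is admissible. The chain rule gives
$$\mathsf B_t(L)\le\mathsf H(C_J)+\sum_{j<J}\mathsf H(C_j\mid C_{j+1},\omega_{t+jm}).$$
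Convolve in $\mathbf k$ and apply the second inequality of (9), with $t_0$ equal to the current time:
$$\mathsf B_t(L)\le O(|\mathbf k|+\eta)+m\sum_{j<J}\mathcal L\bar{\mathsf F}_{t+jm}(\mathbf k)+O_\eta(m).$$

Average this over $\mathbf k=\tau\mathbf w$ with $0\le\tau\le l$. Conditioning decreases entropy, so $\partial_i\bar{\mathsf F}(\tau\mathbf w)\le\partial_i\bar{\mathsf F}(\tau\mathbf w^p)$ for $i\le p$. Hence for $t'\le t+L$,
$$\int_0^l\mathcal L\bar{\mathsf F}_{t'}(\tau\mathbf w)\,d\tau\le\sum_p(\theta_p-\theta_{p+1})\int_0^l\sum_{i\le p}w_i\partial_i\bar{\mathsf F}_{t'}(\tau\mathbf w^p)\,d\tau\le\Theta_{t+L}(l)+O(\eta).$$
Let $m\to0$ and then $\eta\to0$. ∎

### 3.6. Full dimension near the final time

**Lemma 6.** *Fix $\delta>0$ and a nontrivial compact interval in $[0,1)$. For all small $l$, the interval contains a time $t$ with $\mathsf U_t(l)\ge(d-\delta)l$.*

*Proof.* Put $N=N_{l\mathbf w}$ and $z_t=u(s_t)x_t$.

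*Step 1.* For any $\delta'>0$ and all small $l$, we find $t$ in the interval with
$$\mathsf H([z_t]_N)\le\mathsf H([x_t]_N)+\delta'l.\tag{10}$$
Fix a large $J$ and set $\mathbf k=(J+1)l(1,1,1)$. The monotone function $t\mapsto\mathsf F_t(\mathbf k)$ is $O_J(l)$. So on some subinterval $[t',t'']$ of length $Jl$ it increases by $O_J(l^2)$. With $C=[x_{t''}]_{N_{\mathbf k}}$, Lemma 4 gives $\mathsf I(\omega_{t'};C)=O_J(l^2)$.

Put $t_i=t'+il$. Let $\beta_i$ be the block of letters between $t_i$ and $t_{i+1}$. Let $\Gamma_i$ record, to precision $e^{-lM}$, the linear part $(\log r,O)$ of the product of the letters between $t_i$ and $t''$.

Given $\beta_i$, the variables $\Gamma_i$ and $\Gamma_{i+1}$ determine each other. Also $\mathsf I(\beta_i;\Gamma_{i+1})=0$. Thus $\mathsf I(\beta_i;\Gamma_i)=\mathsf H(\Gamma_i)-\mathsf H(\Gamma_{i+1})$. Since $\mathsf H(\Gamma_0)\le d^2l$, some $i<J$ has $\mathsf I(\beta_i;\Gamma_i)\le d^2l/J$. Take $t=t_i$.

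By (5), $z_t=\tilde Oa_{\log r}u(s_{t''})x_{t''}$, where $(\log r,O)$ is the linear part recorded by $\Gamma_i$. This group element expands $\mathfrak g_1,\mathfrak g_2,\mathfrak g_3$ by $\lesssim e^{JlM}$ and fixes $\mathfrak g_0$. By Lemma 2, $(\Gamma_i,\omega_{t''},C)$ therefore determines $[z_t]_N$. The chain rule gives
$$\mathsf I(\beta_i;[z_t]_N)\le\mathsf I(\beta_i;\Gamma_i)+\mathsf I(\mathcal F_{t''};\omega_{t''})+\mathsf I(\omega_{t'};C)\le d^2l/J+O_J(l^2).$$
Finally, $\beta_i$ specifies $s_t$ up to an error $\lesssim e^{-lM}$, so $\mathsf H([z_t]_N\mid\beta_i)=\mathsf H([x_t]_N)$. This proves (10).

*Step 2.* Take $k$ from Lemma 1 for $\delta/2$, and take $\delta'=\delta/(2k)$. Using $k$ copies of $\omega_t$, put $S_j=s^1+\dots+s^j$ and $y_j=u(S_j)x_t$. By Lemma 2(4) and the independence statements in §3.1,
$$\mathsf H([y_j]_N)-\mathsf H([y_{j-1}]_N)=\mathsf I(\omega^j;[y_j]_N)\le\mathsf I\big(\omega^j;[u(s^j)x_t]_N,\omega^1,\dots,\omega^{j-1}\big).$$
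The right side equals $\mathsf H([z_t]_N)-\mathsf H([x_t]_N)$. Hence $\mathsf H([y_k]_N)\le\mathsf H([x_t]_N)+\delta l/2$.

Recording $S_k$ to any precision $e^{-o(M)}$ costs zero $\mathsf H$. So $[y_k]_{N^U}$ and $[x_t]_{N^U}$ determine each other. By the injectivity radius bound, $[y_k]_N$ and $\mathcal F_t$ also determine $S_k$ to precision $e^{-lM}$.

With probability $1-o(1)$, the law of $\omega_t$ given $\mathcal F_t$ has relative entropy $o(M)$. Lemma 1 therefore gives
$$\mathsf H([y_k]_N)\ge\mathsf H([x_t]_{N^U})+\mathsf H([y_k]_N\mid\mathcal F_t)\ge\mathsf H([x_t]_{N^U})+(d-\delta/2)l.$$
Comparing the two bounds proves the lemma. ∎

**Lemma 7.** *$\mathsf D_{1-l}(l)=o(l)$ as $l\to0$.*

*Proof.* Let $\beta=\sup_{t<1}\liminf_{l\to0}\Theta_t(l)/l$, which is finite. Lemma 5 gives $\Theta_t(L)\le\mathsf B_t(L)\le\beta L$ for $t+L<1$. By continuity in $L$, also $\Theta_{1-l}(l)\le\beta l$.

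Fix $\delta>0$. Choose $t_0<1$ with $\Theta_{t_0}(l)\ge(\beta-\delta)l$ for all small $l$. By Lemma 6, choose $t\in[t_0,(1+t_0)/2]$ with $\mathsf U_t(l)\ge(d-\delta)l$. Then $\Theta_t(l)\ge(\beta-\delta)l$, and Lemma 5 gives $\theta_3\mathsf D_t(l)\le2\delta l$.

Between times $t$ and $1-l$, every $E_i(\cdot,l)$ is non-decreasing, while $\Theta(l)$ increases by at most $\delta l$. So $E_2$ increases by at most $\delta l/(\theta_2-\theta_3)$, and $E_3$ does not decrease. Hence $\mathsf D_{1-l}(l)=O(\delta l)$. ∎

### 3.7. The contradiction

Fix $l\in(0,1)$, and put $t=1-l$ and $N=N_{l\mathbf w}$. We show that $\mathsf D_t(l)\ge\gamma l/2$, contradicting Lemma 7.

The function $G_{O,\tau}(x)$ is uniformly Lipschitz in $(O,\tau)$. By (6), there is a deterministic set of $e^{o(M)}$ parameters $(O,\tau)$, all with $\tau=lM+o(M)$, over which $\max|G_{O,\tau}(x_t)|>3\zeta/4$. Let $\mathcal E\subset X$ be the set where this maximum exceeds $\zeta/2$.

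By (8) and the moment bound on $\sigma$, for $N(Y)\le\rho\le1$,
$$|G_{O,\tau}(e^Yx)-G_{O,\tau}(x)|\ll\int\min\big(1,e^{o(M)}\rho(1+|s|)^2\big)\,d\sigma\lesssim\rho^{\gamma/2}.$$
So we may choose $B=\rho B_N$, with $\rho=e^{-o(M)}$, such that $\exp(B)^3x_t\subset\mathcal E$ always.

Take $R=e^{o(M)}$ with $1/R$ and $\sigma(|s|>R)$ much smaller than $\zeta$. Let $\Pi=a_{\tau'}u(v')$, with $\tau',v'$ uniform subject to $|\tau'|,|v'|\le1/R$. We claim that
$$\operatorname{Prob}(\Pi x\in\mathcal E)\lesssim e^{-\gamma lM/2}\qquad\text{for every }x\in X.\tag{11}$$
Fix $(O,\tau)$. Put $\Upsilon(z)=F(\tilde Oa_\tau u(z)x)\mathbf 1_{|z|\le5R}$ and $v''=e^{-\tau}O^{-1}v$. Up to an error $\zeta/4$, the value $G_{O,\tau}(\Pi x)$ equals
$$\int\big(\Upsilon(e^{-\tau'}s+v'+v'')-\Upsilon(e^{-\tau'}s+v')\big)\,d\sigma(s).\tag{12}$$
Integration by parts and (2) give
$$\int_{-1}^1|\hat\sigma(e^{-\tau'}\xi)|^2d\tau'\ll\iint\min\big(1,|\xi\cdot(s-s')|^{-1}\big)\,d\sigma(s)\,d\sigma(s')\ll|\xi|^{-\gamma/2}.$$
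By Plancherel's theorem in $v'$, the mean square of (12) is
$$\lesssim\sup_\xi\ \min(1,e^{-\tau}|\xi|)^2|\xi|^{-\gamma/2}\lesssim e^{-\gamma lM/2}.$$
Chebyshev's inequality and a union bound prove (11).

Now fix a cell of $N_{l\mathbf w^2}$ with centre $p$. Consider the $N$-cells that $x_t$ can occupy while lying in it. The neighbourhoods of their centres lift to disjoint sets $\exp(B)g_i$ inside $\{g\in\mathcal S:gp\in\mathcal E\}$, where $\mathcal S$ has the form
$$\exp\{Y:|Y|\le c,\ N_{l\mathbf w^2}(Y)\lesssim1\}.$$
By (7), all the sets $\Pi^{-1}\mathcal S$ lie in a single set of Haar measure $\lesssim\operatorname{vol}B_{N_{l\mathbf w^2}}$. Invariance of Haar measure, Fubini and (11) give
$$\operatorname{vol}\{g\in\mathcal S:gp\in\mathcal E\}\lesssim e^{-\gamma lM/2}\operatorname{vol}B_{N_{l\mathbf w^2}}.$$
There are therefore $\lesssim e^{(d(d+2)-\gamma/2)lM}$ such $N$-cells. So $\mathsf D_t(l)\ge\gamma l/2$, and Theorem B is proved. ∎

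## 4. Lattices along the manifold

It suffices to prove Theorem A in a small open ball $B$ about a point satisfying its hypotheses. After permuting coordinates, $h=\mathbf F\circ\varphi$ on $3B$, where:

- $\mathbf F(x)=(x,\mathbf f(x))$ is smooth near a closed cube whose interior contains $\overline{\varphi(3B)}$;
- the derivatives of $\mathbf F$ of orders $1,\dots,l_0$ span $\mathbb R^n$ throughout this cube;
- $\varphi$ satisfies (1) with some $\alpha\le1$, and $(D\varphi)^{\pm1}$ are bounded.

Put $\nu_0=\varphi_*(\sigma|_B)$. Let $j=\lfloor t/\ell\rfloor$, with $t$ large. Suppose $b_j\in2B$ and (3) holds with $T=t$ and $\delta$ small. Then
$$\varphi(s)=\varphi(b_j)+r_jA_js_j+O(e^{-(1+\alpha/2)t}),\qquad A_j=D\varphi(b_j)O_j.\tag{13}$$

Define a unimodular matrix $\mathsf n(x)$ by $\mathsf n(x)(p_1,q,p_2)=(\mathbf y,q,\mathbf w)$, where
$$\mathbf y=p_1+qx,\qquad\mathbf w=p_2+q\mathbf f(x)-D\mathbf f(x)\mathbf y.$$
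Set
$$\Lambda_T(x)=\operatorname{diag}\big(e^{\frac T{n+1}}I_d,\ e^{-\frac{nT}{n+1}},\ e^{\frac T{n+1}}I_{n-d}\big)\,\mathsf n(x)\mathbb Z^{n+1}.$$
Taylor's formula gives
$$\Lambda_T(x+\xi)=\big(I+O(|\xi|+e^T|\xi|^2)\big)\,u(e^T\xi)\,\Lambda_T(x).\tag{14}$$

**Lemma 8.** *There is $\kappa>0$ such that for every $\delta>0$ there is $c>0$ with*
$$\nu_0\{x:\operatorname{sys}(g\Lambda_T(x))<e^{-\delta T}\}\ll e^{-cT},$$
*uniformly over unimodular $g$ with $\|g^{\pm1}\|\le e^{\kappa T}$.*

*Proof. Step 1.* Fix $D$ and $\delta_1>0$. Assign to each $C\in\mathcal D_t$ a polynomial $P_C$ of degree at most $D$. We claim that, uniformly in this assignment,
$$\nu_0\{x:|P_C(x)|<e^{-\delta_1t}\textstyle\sup_C|P_C|\text{ for }C=\mathcal D_t(x)\}\ll e^{-ct}.\tag{15}$$
We may assume $\delta_1<\alpha/10$. Apply (13) at scale $2^{-t}$, with a parameter $\delta'$ in (3) that is much smaller than $\delta_1$. Given the first $j$ letters, only $e^{O(\delta't)}$ cubes $C$ are relevant. For each of them, the polynomial $z\mapsto P_C(\varphi(b_j)+r_jA_jz)$ has norm at least $e^{-O(\delta't)}\sup_C|P_C|$. Its value at $s_j$ differs from $P_C(\varphi(s))$ by $O(e^{-\alpha t/4}\sup_C|P_C|)$. Now (2) and a union bound give (15).

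*Step 2.* Take $\kappa=1/(2(n+1)(n+l_0))$. Call the dyadic cubes of one fixed side $\asymp e^{-\kappa T}$ *initial*. On each initial cube, replace $\mathbf f$ by its Taylor polynomial of a fixed degree greater than $3/\kappa$. This changes $g\Lambda_T(x)$ by a bounded matrix.

For a rational subspace $\Delta\subset\mathbb R^{n+1}$, let $P_\Delta(x)$ be the squared covolume of the corresponding sublattice of $g\Lambda_T(x)$. It is now a polynomial of bounded degree.

Let $1\le i=\dim\Delta\le n$. Write the integral Plücker vector of $\Delta$ as $\pi_0+e_q\wedge\pi_1$, where $\pi_0,\pi_1$ involve only the $n$ coordinates other than $q$. Some coordinate of $\pi_0+\mathbf F(x)\wedge\pi_1$ has the form $a_0+a\cdot\mathbf F(x)$ with $(a_0,a)$ a nonzero integer vector. Then
$$P_\Delta(x)^{1/2}\gg e^{T/(n+1)-n\kappa T}|a_0+a\cdot\mathbf F(x)|.$$
By nondegeneracy, the last factor has supremum $\gg e^{-l_0\kappa T}$ on the initial cube. Hence $\sup P_\Delta\ge1$ there for large $T$.

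*Step 3.* For a dyadic subcube $C$ and a subspace $\Delta$ of dimension $i$, put
$$H_\Delta(C)=\log\textstyle\sup_CP_\Delta+\delta T\,i(n+1-i).$$
This is zero for $i=0$ and $i=n+1$. On passing to a child cube it does not increase, and it decreases by $O(1)$. Covolumes satisfy $P_{\Delta\cap\Delta'}P_{\Delta+\Delta'}\le P_\Delta P_{\Delta'}$ [EMM]. Suprema of polynomials of bounded degree are multiplicative up to constants. So for distinct $\Delta,\Delta'$ of equal dimension,
$$H_{\Delta\cap\Delta'}+H_{\Delta+\Delta'}\le H_\Delta+H_{\Delta'}-2\delta T+O(1).$$

Call $C$ *good* if $H_\Delta(C)\ge-\delta T/2$ for all $\Delta$. By the last inequality, a good cube has at most one $\Delta$ of each dimension with $H_\Delta(C)\le0$. Apply (15) to these subspaces at every level from the initial one to $5T$. Outside a set of measure $O(e^{-cT})$, we get $P_\Delta(x)\ge e^{-\delta T/4}\sup_CP_\Delta$ whenever $C\ni x$ is good and $H_\Delta(C)\le0$.

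For such $x$, every cube containing it at these levels is good. Otherwise take the first bad cube, with witness $\Delta$. Let $C\ni x$ be the first cube with $H_\Delta(C)\le0$. Then $H_\Delta(C)\ge-O(1)$, so $C$ precedes the bad cube and is good. It follows that $H_\Delta\ge-\delta T/4-O(1)$ on all smaller cubes containing $x$, a contradiction.

On a cube of level $\lfloor5T\rfloor$, the lattice varies by a bounded matrix. Taking $\dim\Delta=1$ gives $\operatorname{sys}(g\Lambda_T(x))\gg e^{-(n+1)\delta T}$. Rename $\delta$. ∎

Fix a Lipschitz function $\chi\ge0$, compactly supported in $B$, with $\int\chi\,d\sigma=1$. Put $\nu=\varphi_*(\chi\sigma)$.

**Lemma 9.** *For each $\eta\in(0,1)$ there is $c>0$ with the following property. Let $\Xi$ be a function on the chart cube and $F$ a function on $X$, both with values in $[0,1]$. If $\operatorname{Lip}\Xi\le e^{(1-\eta)T}$, $\operatorname{Lip}F\le e^{cT}$ and $|v|\le e^{cT}$, then*
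$$\int\Xi(x)\big(F(u(v)\Lambda_T(x))-F(\Lambda_T(x))\big)\,d\nu(x)=O(e^{-cT}).$$

*Proof.* Since $\operatorname{Lip}(F\circ u(v))\ll(1+|v|)^2\operatorname{Lip}F$, rescaling and telescoping reduce the claim to $1$-Lipschitz $F$ and $|v|$ below a small constant.

Choose $\mu>0$ small in terms of $\alpha,\kappa,\eta$. Use (13) with $t=(1-\mu)T$ and $\delta<\mu/3$. Outside an exponentially small event, $\chi(s)\Xi(\varphi(s))$ is exponentially close to $\chi(b_j)\Xi(\varphi(b_j))$. Where the latter is nonzero, $s\in B$, and (14) gives
$$\Lambda_T(\varphi(s))=\big(I+O(e^{-\alpha T/4})\big)\,\tilde A_j\,a_Mu(s_j)y.$$
Here $M=T+\log r_j\in[\mu T/2,2\mu T]$ and $y=a_{-M}\tilde A_j^{-1}\Lambda_T(\varphi(b_j))$.

Condition on the first $j$ letters and apply Theorem B to a fixed multiple of $F\circ\tilde A_j$. It remains to bound the average of its last term. For $0\le\tau\le M$, the lattice $a_\tau u(s_j)y$ is within bounded distance of $a_{-i}\Lambda_T(\varphi(s))$ for some integer $i\in[0,2\mu T]$. Lemma 8 and a union bound over $i$ show that this average is exponentially small. ∎

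## 5. Proof of Theorem A

We treat both kinds of approximation together. Write lattice vectors as $(\xi_1,\xi_2,\xi_3)$.

- For $W$, let $L_T=\Lambda_T$, $(\xi_1,\xi_2,\xi_3)=(\mathbf y,q,\mathbf w)$ and $d_1=d$. Then $u(v)$ adds $\xi_2v$ to $\xi_1$.
- For $W^*$, let $L_T$ be the dual lattice, $(\xi_1,\xi_2,\xi_3)=(q,\mathbf y,\mathbf w)$ and $d_1=1$. Then $u(v)$ adds $-v\cdot\xi_2$ to $\xi_1$. The vectors of $L_0(x)$ are $(a_0-a\cdot\mathbf F(x),\ a_1+D\mathbf f(x)^{\top}a_2,\ a_2)$, with $a_0$ and $a=(a_1,a_2)$ integral.

Write $u_v$ for this action. In both cases $\xi_1\in\mathbb R^{d_1}$ and $\xi_2\in\mathbb R^{d+1-d_1}$. Lemmas 8 and 9 hold for $L_T$, because duality is an isometry of $X$ and $\operatorname{sys}(\Lambda^*)\gg\operatorname{sys}(\Lambda)^n$. The *box with sides* $(\rho_1,\rho_2,\rho_3)$ is $\{|\xi_i|\le\rho_i,\ i=1,2,3\}$.

**Lemma 10.** *Fix $A>0$. For large $T$ and every box $\mathcal R$ with sides in $[T^{-A},T^A]$,*
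$$\nu\{x:L_T(x)\cap\mathcal R\ne\{0\}\}\le C_n\operatorname{vol}\mathcal R,$$
*where $C_n$ depends only on $n$.*

*Proof.* Let $R=e^{c_1T}$ with $c_1>0$ small. Take a Lipschitz bump between $\mathbf 1_{\mathcal R}$ and $\mathbf 1_{2\mathcal R}$, and apply Lemma 9 to its maximum over nonzero lattice vectors. It then suffices to bound, for $x$ outside an exponentially small set, the proportion of $|v|\le R$ for which $u_vL_T(x)$ meets $2\mathcal R\setminus\{0\}$.

Put $Q_0=R^{-(d_1+1/2)/(d+1)}$, so that $Q_0R\ge R^{1/(2d+2)}$. For $Q=2^iQ_0\le4\rho_2$ with $i\geq0$, let $\mathcal R_Q$ have sides $(2QR,Q,2\rho_3)$. Every relevant vector with $|\xi_2|\le Q$ lies in $\mathcal R_Q$.

Apply Lemma 8, with $\delta$ much smaller than $c_1$, to the unimodular diagonal matrices that make the sides of these boxes equal. Outside an exponentially small set, each resulting lattice has $\operatorname{sys}\ge e^{-\delta T}$, and hence covering radius $O(e^{n\delta T})$. Since $\operatorname{vol}\mathcal R_{Q_0}\le T^{O(1)}R^{-1/2}$, that box contains no nonzero lattice vector. Moreover,
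$$\#(L_T\cap\mathcal R_Q)\ll_n\operatorname{vol}\mathcal R_Q+e^{O(\delta T)}.$$
A vector with $Q/2<|\xi_2|\le Q$ enters $2\mathcal R$ for a proportion $\ll_n(\rho_1/QR)^{d_1}$ of the $v$. Summing over $Q$ gives
$$O_n(\operatorname{vol}\mathcal R)+T^{O(1)}e^{O(\delta T)}R^{-1/(2d+2)}.$$
The exponentially small errors are absorbed by $\operatorname{vol}\mathcal R\ge T^{-O(1)}$. ∎

For $W$, put $e^{nT_j/(n+1)}=2^j$ and $m_j=2^j\psi(2^j)^n$. For $W^*$, put $e^{T_j/(n+1)}=2^j$ and $m_j=2^{nj}\psi(2^j)$. In each case the series in Theorem A converges exactly when $\sum m_j$ does. The *height* of a solution is $q$ or $\|a\|_\infty$, respectively.

### Convergence

A solution of height in $[2^j,2^{j+1})$ gives a nonzero vector of $L_{T_j}(x)$ in a box of volume $O(m_j+j^{-2})$, with sides between $j^{-2}$ and $O(1)$. Lemma 10 and Borel–Cantelli show that $\nu$-almost every $x$ has only finitely many solutions. Since $\chi$ is arbitrary, this proves the convergence case.

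### Divergence

**Normalization.** Put $\mu_j=\min(m_j,1)$ and discard all $j$ with $\mu_j<j^{-2}$. The sum $\sum\mu_j$ still diverges. For a small constant $c_2>0$, consider the box with sides
$$(c_2\mu_j^{1/n},\,1,\,c_2\mu_j^{1/n})\ \text{ for }W,\qquad(c_2\mu_j,\,c_2,\,c_2)\ \text{ for }W^*.$$
A vector of $L_{T_j}(x)$ in this box with $\xi_2\ne0$ gives a solution of height at most $2^j$.

A unimodular block-scalar matrix of norm $j^{O(1)}$ carries this box to one with sides $(\rho_j,1,1)$. Here $\rho_j\le1$ and $p_j:=\rho_j^{d_1}\asymp\mu_j$. Write the resulting lattice as $L_j'=D_jL_0$, with $D_j$ block-scalar. Lemmas 9 and 10 apply to $L_j'$.

We have $D_ju_vD_j^{-1}=u_{K_jv}$, where $K_j\asymp e^{T_j}\mu_j^{1/d-1/n}$ for $W$ and $K_j\asymp e^{T_j}$ for $W^*$. Consider the indices with $K_j$ in a given dyadic interval. Either there are boundedly many, or their $\mu_j$ are comparable to terms of a geometric progression with fixed ratio less than one. Keep only one index with largest $\mu_j$ from each interval. Then
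$$\sum_jp_j=\infty,\qquad\sum_{i:\,K_i\le K_j}K_i/K_j\ll1.\tag{16}$$

**Test functions.** By Minkowski's theorem, there is $C_1=C_1(n)\ge1$ such that every unimodular lattice has a nonzero vector in the box $(C_1,\frac12,\frac12)$. By Lemma 10, there is $\epsilon_0=\epsilon_0(n)\in(0,\frac12)$ such that for large $j$, with $\nu$-probability at least $\frac12$, the lattice $L_j'$ has no nonzero vector in the box $(C_1,\epsilon_0,\frac12)$. On that event, $\operatorname{sys}L_j'\ge\epsilon_0$, and the Minkowski vector has $|\xi_2|>\epsilon_0$.

Put $R_0=1+C_1/\epsilon_0$ and $\epsilon_1=\epsilon_0/(1+R_0)$. Define
$$F_j(L)=\chi_0(L)\max_{\xi\in L}\chi_j(\xi),\qquad f_j(x)=F_j(L_j'(x)),$$
using Lipschitz cutoffs with values in $[0,1]$ such that:

- $\chi_0=1$ on $\{\operatorname{sys}\ge\epsilon_1\}$ and $\chi_0=0$ on $\{\operatorname{sys}\le\epsilon_1/2\}$;
- $\chi_j=1$ on $\{|\xi_1|\le\rho_j/2,\ \epsilon_0\le|\xi_2|\le\frac12,\ |\xi_3|\le\frac12\}$;
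- $\chi_j$ is supported in $\{|\xi_1|\le\rho_j,\ \epsilon_0/2\le|\xi_2|\le1,\ |\xi_3|\le1\}$.

We can arrange $\operatorname{Lip}F_j\le j^{O(1)}$. If $f_j(x)>0$, there is a solution of height $\asymp2^j$.

**First moment.** On the event above, the Minkowski vector shows that $F_j(u_vL_j')=1$ for a set of $|v|\le R_0$ of measure $\gg_np_j$. Averaging Lemma 9 over $v$ gives, for large $j$,
$$\int f_j\,d\nu\gg_np_j.\tag{17}$$

**Second moment.** Fix any lattice $L$ and any unit cube of parameters $v$. Because of $\chi_0$, only $O_n(1)$ lattice vectors can contribute to $F_j(u_vL)$ on that cube. So the support of this function there is covered by $O_n(1)$ neighbourhoods, of width $O_n(\rho_j)$, of affine subspaces of codimension $d_1$. In particular, its integral over the cube is $O_n(p_j)$.

Suppose $K_i\le K_j$. Cover the support of $F_i(u_vL)$ in the unit cube by cubes of side $K_i/K_j$. Their total volume is $\ll_n(\rho_i+K_i/K_j)^{d_1}$. Applying the previous bound for $F_j$ on each of them gives
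$$\int_{[0,1]^d}F_i(u_vL)\,F_j(D_jD_i^{-1}u_vL)\,dv\ll_n(p_i+K_i/K_j)\,p_j.\tag{18}$$

Fix a small $\eta>0$. If $|i-j|\le\eta\min(i,j)$, the function $F_i\cdot(F_j\circ D_jD_i^{-1})$ has Lipschitz constant $e^{O(\eta i)}$. Lemma 9 with $\Xi=1$ then shows that $\int f_if_j\,d\nu$ obeys the bound (18), up to an error $O(e^{-c\max(i,j)})$.

If instead $j>(1+\eta)i$, then $\operatorname{Lip}f_i\ll e^{T_i}i^{O(1)}\le e^{(1-\eta/3)T_j}$ for large $j$. Lemma 9 with $\Xi=f_i$ and $F=F_j$, averaged over a unit cube of $v$, gives
$$\int f_if_j\,d\nu\le O_n(p_j)\int f_i\,d\nu+O(e^{-cj}).$$
The same argument with $\Xi=1$ gives $\int f_i\,d\nu\ll_np_i$ for large $i$.

Let $S=\sum f_j$ and $\Sigma=\sum p_j$, summed over the retained indices in $[j_0,j_1]$, with $j_0$ large. By (16), (17) and the two correlation bounds,
$$\int S\,d\nu\gg_n\Sigma,\qquad\int S^2d\nu\le O_n(\Sigma^2)+O(\Sigma+1).$$
Apply Cauchy–Schwarz, let $j_1\to\infty$, and then let $j_0\to\infty$. The set of $x$ with infinitely many solutions has $\nu$-measure at least $c_n>0$, and $c_n$ does not depend on $\chi$.

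Let $\mathcal A$ be the preimage under $h$ of $W(\psi)$ or $W^*(\psi)$, as appropriate. We have shown that $\int_{\mathcal A}\chi\,d\sigma\ge c_n\int\chi\,d\sigma$ for every nonnegative Lipschitz $\chi$ compactly supported in $B$. Hence $\mathbf 1_{\mathcal A}\ge c_n$ holds $\sigma$-almost everywhere on $B$, so $\mathcal A$ has full measure there. This proves Theorem A. ∎
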